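\documentclass[11pt]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\title{Affine Lefschetz theorems for overconvergent isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\DH}{\mathcal D({}^\dagger H)}
\newcommand{\tube}{{]X[}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Kos}{\mathrm{Kos}}

\begin{document}

\maketitle

\begin{abstract}
We prove that the rigid cohomology of an affine variety vanishes above the dimension, for arbitrary singularities and for every overconvergent isocrystal, with or without a Frobenius structure.
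We also prove the companion statement with compact support for local complete intersections, and the weak Lefschetz theorem follows.
The main step is that rigid cohomology is computed on a single closed tube by a finite complex of differential operators which does not depend on the isocrystal.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

A complex affine variety $X$ of dimension $d$ has the homotopy type of a cell complex of real dimension at most $d$.
This is due to Aldo Andreotti and Theodore Frankel (\cite{AF59}) when $X$ is smooth, and it remains true with any singularities (see \cite{Hamm83}).
In particular, every local system $E$ on $X$ satisfies
\begin{equation} \label{first}
\mathrm H^i(X, E) = 0 \quad \text{for } i > d.
\end{equation}
When $X$ is a local complete intersection of pure dimension $d$, we also have
\begin{equation} \label{second}
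\mathrm H^i_{\mathrm c}(X, E) = 0 \quad \text{for } i < d,
\end{equation}
and this gives the Lefschetz theorem on hyperplane sections.
Both statements hold in $\ell$-adic cohomology by the vanishing theorem of Michael Artin (\cite{SGA4}).

In characteristic $p$, the $p$-adic counterpart of a local system is an overconvergent isocrystal, and its cohomology is the rigid cohomology of Pierre Berthelot (\cite{Ber86}, \cite{LS07}).
Assertion \eqref{first} has been available in two situations.
If $X$ is smooth, then it lifts to characteristic zero and its cohomology is computed by a de Rham complex of length $d$.
If there is a Frobenius structure, one may use the theory of Tomoyuki Abe and Daniel Caro, who showed that direct image along an affine morphism is right $t$-exact on overholonomic $F$-complexes (proposition 1.3.13 of \cite{AC18}).
This is how Jefferson Baudin obtains \eqref{first} for constant coefficients on a singular variety (theorem 3.2.1 of \cite{Bau25}).
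A weak Lefschetz theorem with constant coefficients may be found in section 11 of \cite{NY19}.
Recently, Junhui Qin built six operations for coefficients without a Frobenius structure, and used them to prove Berthelot's conjecture on smooth proper direct images (\cite{Qin26}).

To our knowledge, \eqref{first} and \eqref{second} have remained open when $X$ is singular and $E$ has no Frobenius structure.
The usual methods break down in this case.
The variety need not lift, and the definition of rigid cohomology only gives vanishing above $n+1$ if $X$ is embedded in $\mathbb A^n$.
The cohomology spaces may have infinite dimension because of Liouville numbers (see section 8 of \cite{Ked22}).
Finally, Artin's induction goes through extensions by zero of local systems, and for those the $p$-adic statement is \emph{false}, already on the affine line (we do this computation in section \ref{tubes}).

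Let $K$ be a complete discretely valued field of characteristic zero with perfect residue field $k$ of characteristic $p > 0$.
Let $X$ be an affine variety of dimension $d$ over $k$ and $E$ any overconvergent isocrystal on $X/K$.
We will show (theorem \ref{artin}) that
$$
\mathrm H^i_{\rig}(X, E) = 0 \quad \text{for } i > d.
$$
If $X$ is a local complete intersection of pure dimension $d$, we will also show (theorem \ref{compact}) that
$$
\mathrm H^i_{\rig,\mathrm c}(X, E) = 0 \quad \text{for } i < d.
$$

The first result comes from a more precise one (theorem \ref{single}).
The tube of $X$ in affine space is the union of closed tubes $V_\eta$ of radius $\eta < 1$.
We build a finite complex of differential operators of infinite order, placed in degrees $\leq d$, that computes $\mathrm H^*_{\rig}(X,E)$ when it is applied to the sections of $E$ on any one $V_\eta$ with $\eta \geq \rho$.
Neither the complex nor the radius $\rho$ depends on $E$.
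It follows that the de Rham cohomology spaces of the closed tubes form an essentially constant system, uniformly in $E$.
This may be compared with the theorems of Roland Huber (\cite{Hub98}) and Kazuhiro Ito (\cite{Ito}) on the \'etale cohomology of tubular neighborhoods.
For constant coefficients, the inverse limit is usually controlled by the finiteness theorem of Elmar Grosse-Kl\"onne (\cite{GK02}), which has no analog for general isocrystals.

Our model is a classical formula in characteristic zero: the de Rham complex of the formal completion along $X$ is the solution complex of the local cohomology of the structural sheaf with support in $X$ (see the work \cite{Meb77} of Zoghman Mebkhout).
The $p$-adic version of this local cohomology is coherent over the ring of differential operators by a theorem of Berthelot, and results of Christine Huyghe provide a finite global resolution.
These finiteness theorems are only applied to constant coefficients.
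The isocrystal enters the proof as a module on which the resulting operators act.

Section \ref{tubes} contains the definitions and a lemma from functional analysis.
In section \ref{operators}, we let differential operators of infinite order act between tubes of different radii.
Section \ref{local} deals with local cohomology and involves no isocrystal.
The two vanishing theorems are proved in sections \ref{vanishing} and \ref{support}.

\section*{Notations and conventions}

We keep $K$ and $k$ as above and write $\cV$ for the valuation ring.
We do not treat non discrete valuations or imperfect residue fields.
A \emph{variety} is a separated scheme of finite type over $k$.

Analytic spaces are Berkovich spaces, and all radii belong to $|K^\times|^{\mathbb Q}$.
We write $\DD^n(\rho^+)$ and $\DD^n(\rho^-)$ for the closed and open polydiscs.
We fix coordinates $x = (x_1, \dots, x_n)$ with $n \geq 1$, and set $\DD := \DD^n(1^+)$ and $\partial^{[\alpha]} := \partial^\alpha/\alpha!$.
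If $\mathcal F$ is a sheaf defined near a compact subset $W$ of $\mathbb A^{n,\mathrm{an}}_K$, then $\mathcal F(W)$ is the space of \emph{germs} of sections along $W$.
For example,
$$
A := \cO(\DD) = K\langle x \rangle^\dagger
$$
is the ring of series that converge on some polydisc of radius $> 1$.
We refer to \cite{GK00} for the basic properties of such dagger algebras (they are noetherian, and $K\langle x \rangle^\dagger$ is regular and has Weierstrass division).

Modules are left modules unless otherwise stated.
A complex is \emph{strictly perfect} if it is bounded and its terms are finite projective modules.
If $u = (u_1, \dots, u_r)$ is a family of commuting endomorphisms of $M$, then $\Kos(u; M)$ is the Koszul complex, placed in degrees $-r, \dots, 0$.
When $M$ is itself a complex, we mean the total complex.

\section{Tubes and rigid cohomology} \label{tubes}

\begin{dfn}
A \emph{domain} is a subset $W \subset \DD$ defined by finitely many inequalities of the form $|g| \leq \eta$ or $|g| \geq \eta$, with $g \in \cV[x]$ and $0 < \eta \leq 1$.
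If $W$, $W'$ are domains and $\rho \leq 1$, we write $W + \rho \subset W'$ when addition sends $W \times \DD^n(\rho^-)$ into $W'$.
We call $W$ \emph{$\rho$-stable} if $W + \rho \subset W$.
\end{dfn}

Here, $W \times \DD^n(\rho^-)$ is the inverse image of $W$ in $\DD \times \DD^n(\rho^-)$.
On $\DD \times \DD$, every $g \in \cV[x]$ satisfies $|g(x + \xi) - g(x)| \leq \max |\xi_i|$.
Therefore, a domain is $\rho$-stable as soon as all the radii in its definition are $\geq \rho$.

For $h \in \cV[x]$, we will use the $1$-stable domain $U_h := \{|h| \geq 1\}$ and its ring
$$
A_h := \cO(U_h) = A\langle z \rangle^\dagger/(1 - hz).
$$

\begin{lem} \label{tate}
If $\mathcal F$ is a coherent sheaf near a domain $W$, then $\mathrm H^q(W, \mathcal F) = 0$ for $q > 0$.
The augmented alternating \v Cech complex of $\mathcal F$ is exact for any finite covering of $W$ by domains.
\end{lem}

\begin{proof}
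The compact set $W$ has a basis of affinoid neighborhoods, obtained by relaxing all the inequalities (including $|x_i| \leq 1$).
The first assertion thus follows from the theorems of Tate and Kiehl.
It implies the second one, because the sheaf version of the \v Cech complex of a finite closed covering is exact, and intersections of domains are domains.
\end{proof}

From now on, we fix $f = (f_1, \dots, f_r)$ in $\cV[x]$.
We let $X \subset \mathbb A^n_k$ be the variety defined by the reductions of the $f_i$, assume that it is not empty, and call $d$ its dimension.
The \emph{tube} $\tube \subset \DD$ is defined by the inequalities $|f_i| < 1$.
It is exhausted by the domains
$$
V_\eta := \{x \in \DD : |f_1(x)|, \dots, |f_r(x)| \leq \eta\}, \quad \eta < 1.
$$
We have $V_\eta + \eta' \subset V_{\eta'}$ for $\eta \leq \eta'$ and, with $y = (y_1, \dots, y_r)$,
$$
\cO(V_\eta) = A\langle y/\eta \rangle^\dagger/(y_1 - f_1, \dots, y_r - f_r).
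$$

We recall Berthelot's definitions, in the form that Bernard Le Stum gave them on Berkovich spaces (\cite{LS11}).
An \emph{overconvergent isocrystal} $E$ on $X/K$ is a vector bundle with an integrable connection on a neighborhood of $\tube$ in $\mathbb A^{n,\mathrm{an}}_K$, whose Taylor isomorphism is defined on a neighborhood of
$$
\{(x, x + \xi) : x \in \tube,\ \xi \in \DD^n(1^-)\}.
$$
If $\iota$ denotes the inclusion of $\tube$ into the first neighborhood, then
$$
\mathrm H^i_{\rig}(X, E) = \mathrm H^i(\tube, \iota^{-1}(E \otimes \Omega^\bullet))
\quad \text{and} \quad
\mathrm H^i_{\rig, \mathrm c}(X, E) = \mathrm H^i(\tube, \mathrm R\iota^{!}(E \otimes \Omega^\bullet)).
$$
Let us write $\mathrm H^i_{\dR}(V_\eta, E)$ for the cohomology of the de Rham complex of $E(V_\eta)$.
The interiors of the $V_\eta$ in $\tube$ cover $\tube$, and lemma \ref{tate} gives exact sequences
\begin{equation} \label{milnor}
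0 \to {\varprojlim}^1\, \mathrm H^{i-1}_{\dR}(V_\eta, E) \to \mathrm H^i_{\rig}(X, E) \to \varprojlim \mathrm H^i_{\dR}(V_\eta, E) \to 0.
\end{equation}

Overconvergence will be used through the following estimate.
Assume that $W + \rho \subset W' \subset \tube$, and let $s \in E(W')$ and $\tau < \rho$.
The Taylor series $\sum \partial^{[\alpha]}(s)\xi^\alpha$ is then defined near the compact set $W \times \DD^n(\tau^+)$.
Hence, there exist an affinoid neighborhood $O$ of $W$ and a constant $C$ such that
\begin{equation} \label{taylor}
\|\partial^{[\alpha]} s\|_O \leq C \tau^{-|\alpha|} \quad \text{for all } \alpha.
\end{equation}

Here is the example mentioned in the introduction.
Let $a \in \mathbb Z_p \setminus \mathbb Z$ be such that $|a + m| \leq |p|^{m}$ for all $m$ in an infinite set $\Sigma \subset \mathbb N$, and let $E$ be the isocrystal on $\mathbb G_{\mathrm m}$ given by the operator $x\partial + a$.
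The cohomology of $\mathbb A^1$ with values in the extension by zero of $E$ is the fiber of the restriction map from the de Rham complex over $A_x$ to the de Rham complex over the Robba ring $\mathcal R$ at the origin.
We have $\mathcal R/A_x = \mathcal A/A$, where $\mathcal A$ is the ring of functions on the open unit disc.
The cohomology space of degree $2$ is therefore the cokernel of $x\partial + a$ on $\mathcal A/A$.
Assume that a series $u = \sum u_m x^m$ satisfies
$$
(x\partial + a)u - \sum_{m \in \Sigma} x^m \in A.
$$
Then $|u_m| \geq |p|^{-m}$ for all large $m \in \Sigma$, so that $u \notin \mathcal A$.
Thus, this space of degree $2$ is not zero, although the line is affine.

We finish this section with some functional analysis.

\begin{dfn}
An \emph{ind-Banach space} is a $K$-vector space $M$ which is the union of an increasing sequence of Banach spaces, its \emph{steps}, with continuous inclusions.
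A family in $M$ is \emph{bounded} if it lies in some step and is bounded there.
A linear map is \emph{bounded} if it sends each step continuously into some step.
We let $M\langle y/\eta \rangle^\dagger$ be the space of series $\sum m_\beta y^\beta$ such that all $m_\beta$ lie in one step and $\|m_\beta\| \theta^{|\beta|}$ is bounded for some $\theta > \eta$.
\end{dfn}

The ring $\cO(W)$ of a domain is an ind-Banach space: its steps are the images of the rings of a basis of affinoid neighborhoods, with the quotient norms.
Finite direct sums and images of bounded idempotents are again ind-Banach spaces.

\begin{lem} \label{baire}
Let $M' \stackrel u\to M \stackrel v\to M''$ be an exact sequence of bounded maps of ind-Banach spaces.
Then any bounded family in $\ker v$ lifts to a bounded family in $M'$.
In particular, a bounded bijection has a bounded inverse, and the functor $M \mapsto M\langle y/\eta \rangle^\dagger$ preserves exact sequences.
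\end{lem}

\begin{proof}
The intersection $Z$ of $\ker v$ with a given step of $M$ is closed in this step.
If $M'_j$ denotes the $j$-th step of $M'$, then $\{(m', m) \in M'_j \times Z : u(m') = m\}$ is a Banach space.
The images of these countably many spaces cover $Z$, so one of them is not meager.
By the open mapping theorem, the corresponding projection onto $Z$ is surjective and open.
This gives the first assertion.
We obtain the second one by lifting unit balls, and the third one by lifting the coefficients of a series after rescaling them.
\end{proof}

\section{Differential operators} \label{operators}

\begin{dfn}
If $W$ is a domain and $\rho \leq 1$, then $D(W, \rho)$ is the space of series $P = \sum a_\alpha \partial^{[\alpha]}$ whose coefficients lie in one step of $\cO(W)$ and satisfy $\|a_\alpha\| \leq C\sigma^{|\alpha|}$ for some $C$ and some $\sigma < \rho$.
\end{dfn}

If $W + \rho \subset W' \subset \tube$, then estimate \eqref{taylor} with $\sigma < \tau < \rho$ shows that $P$ defines a map
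$$
E(W') \to E(W), \quad s \mapsto Ps := \sum a_\alpha \partial^{[\alpha]} s.
$$

\begin{prop} \label{product}
Let $P = \sum a_\alpha \partial^{[\alpha]} \in D(W, \rho)$ and $Q = \sum b_\beta \partial^{[\beta]} \in D(W', \rho')$, with $W + \rho \subset W'$.
\begin{enumerate}
\item The Leibniz formula
$$
PQ := \sum_{\beta, \gamma, \delta} \binom{\beta + \delta}{\beta} a_{\gamma + \delta}\, \partial^{[\gamma]}(b_\beta)\, \partial^{[\beta + \delta]}
$$
defines an element of $D(W, \max(\rho, \rho'))$.
\item If $W' + \rho' \subset W'' \subset \tube$ and $s \in E(W'')$, then $(PQ)s = P(Qs)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma < \rho$ and $\sigma' < \rho'$ be as in the definition, and choose $\sigma < \tau < \rho$ and $\sigma' < \tau' < \rho'$.
Let $O'$ be an affinoid neighborhood of $W'$ on which $\|b_\beta\| \leq C\sigma'^{|\beta|}$.
By compactness, addition sends $O \times \DD^n(\tau^+)$ into $O'$ for any small enough affinoid neighborhood $O$ of $W$.
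Cauchy's inequalities then give, with a new constant,
$$
\|a_{\gamma + \delta}\, \partial^{[\gamma]}(b_\beta)\|_O \leq C (\sigma/\tau)^{|\gamma|} \sigma^{|\delta|} \sigma'^{|\beta|}.
$$
This proves the first assertion.

For the second one, note that $W + \max(\rho, \rho') \subset W''$.
By \eqref{taylor}, we may shrink $O'$ and then $O$ so that the series $Qs$ converges on $O'$ and
$$
\|\partial^{[\beta + \delta]} s\|_O \leq C \max(\tau, \tau')^{-|\beta + \delta|} \leq C \tau^{-|\delta|} \tau'^{-|\beta|}.
$$
If we differentiate $Qs$ term by term, we see that $P(Qs)$ and $(PQ)s$ are two ways of summing the same triple series.
Its general term is bounded on $O$ by $C(\sigma/\tau)^{|\gamma + \delta|}(\sigma'/\tau')^{|\beta|}$, which tends to zero.
\end{proof}

An operator is determined by its action on polynomials.
The second assertion, applied to the trivial isocrystal on $\mathbb A^n_k$, therefore shows that the product is associative.
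Thus, if $W$ is $\rho$-stable, then $D(W, \rho)$ is a ring, and it acts on $E(W)$ when $W \subset \tube$.
All this is compatible with restriction to a smaller $\rho$-stable domain.
We set
$$
R_\rho := D(\DD, \rho) \quad \text{and} \quad R := R_1 = \bigcup_{\rho < 1} R_\rho.
$$
The ring $R$ is the weak completion $A_n(K)^\dagger$ of the Weyl algebra.
If $W$ is $\rho$-stable and $\rho \leq \rho' \leq 1$, then $D(W, \rho')$ is an $(R_\rho, R_{\rho'})$-bimodule.

Each $A_h$ is an $R$-module.
If we replace $\partial^{[\alpha]}$ with a monomial $\zeta^\alpha$, we identify the left $\cO(W)$-module $D(W, 1)$ with the commutative algebra $\cO(W)\langle \zeta \rangle^\dagger$.
In particular, $R \simeq K\langle x, \zeta \rangle^\dagger$ is an ind-Banach space, and so is any finite projective $R$-module.
The estimates above are linear in $P$.
Hence, any $R$-linear map from a finite projective module to another one, or to some $A_h$, is bounded.

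Let $S$ be the \emph{Spencer complex}, that is, the Koszul complex of right multiplication by $\partial_1, \dots, \partial_n$ on $R$.
It is defined over every $R_\rho$, and $\Hom(S, M)$ is the de Rham complex of $M$.

\begin{lem} \label{spencer}
The map $P \mapsto P(1)$ induces a quasi-isomorphism $S \to A$.
\end{lem}

\begin{proof}
Right multiplication by $\partial_i$ sends $\zeta^\alpha$ to $(\alpha_i + 1)\zeta_i\zeta^\alpha$.
Since $|1/m|$ has polynomial growth, this map is injective on $A\langle \zeta_i, \dots, \zeta_n \rangle^\dagger$ with cokernel $A\langle \zeta_{i+1}, \dots, \zeta_n \rangle^\dagger$.
We conclude by induction on $i$.
\end{proof}

The next proposition computes some tensor products over $R$ in terms of the underlying $A$-modules.

\begin{prop} \label{change}
Let $M$ be a bounded complex of $R$-modules whose terms are finite direct sums of modules $A_h$ and whose differentials are bounded.
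Let $L \to M$ be a quasi-isomorphism with $L$ strictly perfect.
Then, for $\eta < 1$ and $g \in \cV[x]$, there are isomorphisms in the derived category of vector spaces
$$
D(V_\eta, 1) \otimes_R L \simeq \Kos(y - f; M\langle y/\eta \rangle^\dagger)
\quad \text{and} \quad
D(U_g, 1) \otimes_R L \simeq \Kos(1 - gz; M\langle z \rangle^\dagger).
$$
\end{prop}

\begin{proof}
By the Jacobian criterion, the Koszul complex of $y - f$ on the regular ring $K\langle x, \zeta, y/\eta \rangle^\dagger$ is a resolution of the quotient ring $\cO(V_\eta)\langle \zeta \rangle^\dagger$.
In other words, the map $\sum P_\beta y^\beta \mapsto \sum f^\beta P_\beta$ induces a quasi-isomorphism of complexes of right $R$-modules
$$
\Kos(y - f; R\langle y/\eta \rangle^\dagger) \to D(V_\eta, 1),
$$
where $f_i$ acts by left multiplication.
Tensoring with $L$ gives a quasi-isomorphism
$$
\Kos(y - f; L\langle y/\eta \rangle^\dagger) \to D(V_\eta, 1) \otimes_R L.
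$$
On the other hand, the cone of $L \to M$ is an exact complex of ind-Banach spaces.
By lemma \ref{baire}, the $A[y]$-linear map $L\langle y/\eta \rangle^\dagger \to M\langle y/\eta \rangle^\dagger$ is a quasi-isomorphism, and so is the induced map on Koszul complexes.
The proof of the second formula is the same, with $1 - gz$ in place of $y - f$.
\end{proof}

\section{Local cohomology} \label{local}

For $I \subset \{1, \dots, r\}$, we write $f_I := \prod_{i \in I} f_i$.

\begin{dfn}
For $h \in \cV[x]$, we let $N(f; h)$ be the \v Cech complex of $R$-modules
$$
A_h \to \bigoplus_{|I| = 1} A_{hf_I} \to \bigoplus_{|I| = 2} A_{hf_I} \to \cdots \to A_{hf_1 \cdots f_r},
$$
placed in degrees $0, \dots, r$.
We call $N(f) := N(f; 1)$ the \emph{local cohomology complex} of $X$.
\end{dfn}

\begin{lem} \label{indep}
If the reduction of $h$ vanishes on $X$, then $N(f; h)$ is acyclic.
Up to quasi-isomorphism, $N(f)$ only depends on the closed subset $X$ of $\mathbb A^n_k$.
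\end{lem}

\begin{proof}
We have $|h| < 1$ on $\tube$.
Hence, the $U_{hf_i}$ cover $U_h$ and lemma \ref{tate} applies.
If we add $h$ to the family $f$, the new local cohomology complex surjects onto $N(f)$ with kernel $N(f; h)[-1]$.
We may therefore compare any two families of equations with their union.
\end{proof}

We set $c := n - d$.

\begin{lem} \label{depth}
There exists a family $g = (g_1, \dots, g_c)$ in $\cV[x]$, whose reductions vanish on $X$, such that $N(g; h)$ has cohomology only in degree $c$ for every $h \in \cV[x]$.
\end{lem}

\begin{proof}
The statement does not involve differential operators, and we may apply an automorphism of $\cV[x]$.
The changes of variables in Nagata's proof of Noether normalization are defined over $\mathbb Z$.
We may thus assume that $X$ is finite over the affine space with coordinates $x' := (x_{c+1}, \dots, x_n)$.
For $j \leq c$, we choose a monic polynomial $g_j \in \cV[x'][x_j]$, of degree $e_j \geq 1$, whose reduction vanishes on $X$.

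We start with the case $h = 1$.
Let $t = (t_1, \dots, t_c)$ be new variables.
For $J \subset \{1, \dots, c\}$, we let $B_J$ be the ring of overconvergent series in $t$ and $x'$ in which $t_j$ may have a negative exponent when $j \in J$.
We have
$$
A_{g_J} = B_J\langle x_1, \dots, x_c \rangle^\dagger/(g_1 - t_1, \dots, g_c - t_c).
$$
By Weierstrass division, this is a free $B_J$-module on the monomials $x_1^{i_1} \cdots x_c^{i_c}$ with $i_j < e_j$.
This basis does not depend on $J$.
As a complex of ind-Banach spaces (use lemma \ref{baire}), $N(g)$ is therefore a finite direct sum of copies of the \v Cech complex of the $B_J$.
We decompose the latter according to the set $J'$ of those $j$ for which the exponent of $t_j$ is negative.
The summand attached to $J'$ is contractible, unless $J' = \{1, \dots, c\}$, in which case it is concentrated in degree $c$.
We obtain an exact sequence of $A$-modules
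$$
0 \to A \to \bigoplus_j A_{g_j} \to \cdots \to A_{g_1 \cdots g_c} \to M \to 0,
$$
in which $M$ is a direct summand of $A_{g_1 \cdots g_c}$ as an ind-Banach space.

By lemma \ref{baire}, this sequence stays exact if we apply $\langle z \rangle^\dagger$.
Multiplication by $1 - hz$ is injective on any module of power series in $z$.
Hence, its cokernels also form an exact sequence, and this is the assertion for $N(g; h)$.
\end{proof}

We now need arithmetic $\cD$-modules.
Let $\mathfrak P$ be the formal projective space of dimension $n$ over $\cV$ and $H$ the hyperplane at infinity in its special fiber.
We write $\cD := \cD^\dagger_{\mathfrak P, \mathbb Q}$.
If $Z$ is a divisor of the special fiber, then $\cO({}^\dagger Z)$ and $\cD({}^\dagger Z)$ denote the sheaves of functions and of differential operators with overconvergent singularities along $Z$, tensored with $\mathbb Q$.
We will use the following known results.

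\begin{thm} \label{known}
\begin{enumerate}
\item \label{flat} \emph{(Berthelot, section 4.3 of \cite{Ber96a})}
The sheaf of rings $\DH$ is coherent, and flat over $\cD$ on both sides.
A coherent $\DH$-module on an open subset of $\mathfrak P$ which vanishes outside $H$ is zero.
\item \label{coh} \emph{(Berthelot, \cite{Ber96b})}
For any divisor $Z$, the $\cD$-module $\cO({}^\dagger Z)$ is coherent.
\item \label{ext} \emph{(Berthelot, section 4.4 of \cite{Ber00}; see also \cite{Car11})}
If $\mathcal M$ is a coherent $\cD$-module, then $\mathcal Ext^i_{\cD}(\mathcal M, \cD) = 0$ for $i > n$.
\item \label{aff} \emph{(Huyghe, \cite{Huy95} and \cite{Huy98})}
We have $\Gamma(\mathfrak P, \DH) = R$ and this ring is coherent.
The functor $\Gamma(\mathfrak P, -)$ is an exact equivalence between coherent $\DH$-modules and finitely presented $R$-modules (on either side).
\item \label{fin} \emph{(Noot-Huyghe, \cite{NH07})}
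The ring $R$ has finite homological dimension.
\end{enumerate}
\end{thm}

If the reduction of $h$ is zero, then $A_h = 0$.
Otherwise, $A_h = \Gamma(\mathfrak P, \cO({}^\dagger Z))$, where $Z$ is the union of $H$ and the zero locus of this reduction.
Thus, $N(f; h)$ is the complex of global sections of a \v Cech complex $\mathcal N(f; h)$ of sheaves on $\mathfrak P$.

\begin{lem} \label{length}
The terms of $\mathcal N(f; h)$ are coherent $\DH$-modules.
For any family $g = (g_1, \dots, g_s)$ with $s \geq 0$, the $R$-module $\mathrm H^s(N(g; h))$ has a resolution of length $\leq n$ by finite projective modules.
This applies in particular to $A_h$.
\end{lem}

\begin{proof}
Assume that $Z \supset H$.
The map $\DH \otimes_{\cD} \cO({}^\dagger Z) \to \cO({}^\dagger Z)$ is surjective, and it is bijective outside $H$.
Its source is coherent by assertion \ref{coh} of theorem \ref{known}.
A local section of its kernel generates a coherent submodule that vanishes outside $H$, and it is therefore zero by assertion \ref{flat}.
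Thus, this map is bijective and $\cO({}^\dagger Z)$ is coherent over $\DH$.

The sheaf $\mathcal M := \mathcal H^s(\mathcal N(g; h))$ is the cokernel of a map between finite sums of such modules.
It is coherent over $\cD$ and satisfies $\DH \otimes_{\cD} \mathcal M = \mathcal M$.
Assertions \ref{flat} and \ref{ext} give
$$
\mathcal Ext^i_{\DH}(\mathcal M, \DH) = \mathcal Ext^i_{\cD}(\mathcal M, \cD) \otimes_{\cD} \DH = 0 \quad \text{for } i > n.
$$
By assertion \ref{aff}, the module $M := \mathrm H^s(N(g; h)) = \Gamma(\mathfrak P, \mathcal M)$ has a resolution by finite free modules, which corresponds to a resolution of $\mathcal M$.
If we dualize the latter and take global sections, we obtain $\mathrm{Ext}^i_R(M, R) = 0$ for $i > n$.
Finally, the projective dimension $e$ of $M$ is finite by assertion \ref{fin}.
If $M \neq 0$, then $\mathrm{Ext}^e_R(M, R) \neq 0$, so that $e \leq n$.
\end{proof}

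\begin{prop} \label{amplitude}
\begin{enumerate}
\item The complex $N(f)$ is quasi-isomorphic to a strictly perfect complex of $R$-modules placed in degrees $\geq -d$.
\item Assume that, near each of its points, the subset $X$ of $\mathbb A^n_k$ is the zero locus of $m$ functions.
Then $\mathrm H^j(N(f)) = 0$ for $j > m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $g$ be as in lemma \ref{depth}.
By lemma \ref{indep}, we may replace $f$ with the union of $f$ and $g$.
The resulting complex has a finite filtration whose quotients are the $N(g; f_I)[-|I|]$.
By lemmas \ref{depth} and \ref{length}, each of them is quasi-isomorphic to a strictly perfect complex placed in degrees $\geq c + |I| - n \geq -d$.
This property is stable under extensions, and the first assertion follows.

For the second one, assertions \ref{flat} and \ref{aff} of theorem \ref{known} show that it is enough to prove that $\mathcal H^j(\mathcal N(f; 1))$ vanishes outside $H$.
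On an affine open subset $\mathfrak U$ of $\mathfrak P \setminus H$, the sections of $\cO({}^\dagger Z)$ are the germs of functions along the tube of $\mathfrak U \setminus Z$ inside the affinoid $\mathfrak U_K$.
The proof of lemma \ref{indep} then applies and shows that we may replace $f$ with any family of functions on $\mathfrak U$ that defines $X \cap \mathfrak U$.
With $m$ functions, there are no terms in degree $> m$.
If $\mathfrak U$ does not meet $X$, the complex is acyclic.
\end{proof}

For example, if $X$ is the origin of the affine line, then $N(x) \simeq (A_x/A)[-1]$ and $A_x/A \simeq R/Rx$.
We obtain the complex $R \stackrel x\to R$, placed in degrees $0$ and $1$.

Let $C(f)$ be the complex obtained from $N(f)$ by removing the first term, renumbered so that it starts in degree $0$.
By lemma \ref{length}, there exists a quasi-isomorphism $L \to C(f)$ with $L$ strictly perfect.
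Using lemma \ref{spencer}, we lift the map $A \to C(f)$, up to homotopy, to a map $S \to L$.
We set $T := \mathrm{Cone}(S \to L)[-1]$.
We then have a quasi-isomorphism $T \to N(f)$ and a termwise split exact sequence of strictly perfect complexes
\begin{equation} \label{fund}
0 \to L[-1] \to T \to S \to 0.
\end{equation}
The next result says that $L$ lives outside the tube and that $T$ lives inside.

\begin{prop} \label{acyclic}
The complex $D(V_\eta, 1) \otimes_R L$ is acyclic for all $\eta < 1$, and the complex $D(U_{f_i}, 1) \otimes_R T$ is acyclic for all $i$.
\end{prop}

\begin{proof}
We use proposition \ref{change}.
The terms of $C(f)\langle y/\eta \rangle^\dagger$ are sums of rings $A_{f_I}\langle y/\eta \rangle^\dagger$ with $I \neq \emptyset$.
If $i \in I$, then $y_i - f_i = -f_i(1 - y_i/f_i)$ is invertible in this ring because $\eta < 1$.
The Koszul complex is therefore acyclic.
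For the second assertion, note that $\Kos(1 - f_iz; N(f)\langle z \rangle^\dagger)$ is quasi-isomorphic to $N(f; f_i)$, which is acyclic by lemma \ref{indep}.
\end{proof}

\section{Closed tubes and vanishing} \label{vanishing}

The ring $R$ does not act on $E(V_\eta)$, and we must first descend to some $R_\rho$.
For $\rho < 1$, we consider the $\rho$-stable domains $W_{i, \rho} := \{|f_i| \geq \rho\}$.

\begin{lem} \label{descent}
There exists $\rho < 1$ such that the sequence \eqref{fund} comes from a termwise split exact sequence of strictly perfect complexes of $R_\rho$-modules
$$
0 \to L_\rho[-1] \to T_\rho \to S_\rho \to 0,
$$
where $S_\rho$ is the Spencer complex, and such that
\begin{enumerate}
\item $T_\rho$ is homotopy equivalent to a strictly perfect complex placed in degrees $\geq -d$,
\item $D(W_{i, \rho}, \rho) \otimes_{R_\rho} T_\rho$ is a contractible complex of $D(W_{i, \rho}, \rho)$-modules for all $i$.
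\end{enumerate}
\end{lem}

\begin{proof}
We have $R = \varinjlim R_\rho$, and we claim that
$$
D(U_{f_i}, 1) = \varinjlim_{\rho \to 1} D(W_{i, \rho}, \rho).
$$
The map from right to left is surjective because any neighborhood of $U_{f_i}$ is a neighborhood of $W_{i, \rho}$ for $\rho$ close to $1$.
It is injective because the kernel of $\cO(W_{i, \rho}) \to A_{f_i}$ is finitely generated, and therefore dies in some $\cO(W_{i, \rho'})$.

Both properties hold in the limit, by propositions \ref{amplitude} and \ref{acyclic}.
Indeed, a quasi-isomorphism between strictly perfect complexes is a homotopy equivalence.
Now, strictly perfect complexes, their morphisms and their homotopies are given by finitely many matrices that satisfy finitely many identities.
Everything thus descends to some $\rho < 1$.
\end{proof}

We fix such a $\rho$, which only depends on $f$.
If $W \subset \tube$ is a $\rho$-stable domain and $E$ is an overconvergent isocrystal on $X$, we set
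$$
T(W, E) := \Hom_{R_\rho}(T_\rho, E(W)) \quad \text{and} \quad L(W, E) := \Hom_{R_\rho}(L_\rho, E(W)).
$$
For $\rho \leq \eta < 1$, we obtain exact sequences of complexes, compatible with restriction,
\begin{equation} \label{three}
0 \to (E \otimes \Omega^\bullet)(V_\eta) \to T(V_\eta, E) \to L(V_\eta, E)[1] \to 0.
\end{equation}
We will see that the cohomology of the middle term does not depend on $\eta$, and that the last term disappears in the limit.

\begin{prop} \label{constant}
If $\rho \leq \eta \leq \eta' < 1$, then the restriction map $T(V_{\eta'}, E) \to T(V_\eta, E)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
We cover $V_{\eta'}$ with $V_\eta$ and the domains $V_{\eta'} \cap W_{i, \eta}$ for $i = 1, \dots, r$.
All their intersections are $\rho$-stable.
By lemma \ref{tate}, the \v Cech complex $\check C$ of $E$ for this covering is a finite resolution of the $R_\rho$-module $E(V_{\eta'})$.
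It surjects onto $E(V_\eta)$, placed in degree $0$.
The terms of the kernel are sums of modules $E(W)$, where $W$ is $\rho$-stable and contained in some $W_{i, \rho}$.
The ring $D(W_{i, \rho}, \rho)$ acts on such a module, and the complex
$$
T(W, E) = \Hom_{D(W_{i, \rho}, \rho)}\left(D(W_{i, \rho}, \rho) \otimes_{R_\rho} T_\rho, E(W)\right)
$$
is acyclic by lemma \ref{descent}.
It follows that both maps
$$
T(V_{\eta'}, E) \to \Hom_{R_\rho}(T_\rho, \check C) \to T(V_\eta, E)
$$
are quasi-isomorphisms.
\end{proof}

\begin{prop} \label{null}
If $\rho \leq \eta < 1$, then there exists $\eta'$ with $\eta \leq \eta' < 1$ such that, for every $E$, the restriction map $L(V_{\eta'}, E) \to L(V_\eta, E)$ is homotopic to zero.
\end{prop}

\begin{proof}
Since $V_\eta$ is $\rho$-stable, $D(V_\eta, 1)$ is an $(R_\rho, R)$-bimodule.
We consider the morphism of complexes of $R_\rho$-modules
$$
u : L_\rho \to D(V_\eta, 1) \otimes_{R_\rho} L_\rho = D(V_\eta, 1) \otimes_R L, \quad l \mapsto 1 \otimes l.
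$$
Its source is strictly perfect, and its target is acyclic by proposition \ref{acyclic}.
Hence, $u$ is homotopic to zero.
Now, $D(V_\eta, 1)$ is the increasing union of the $R_\rho$-bimodules $D(V_\eta, \eta')$ for $\eta \leq \eta' < 1$.
It follows that the map
$$
u' : L_\rho \to D(V_\eta, \eta') \otimes_{R_\rho} L_\rho
$$
is already homotopic to zero for some $\eta'$.
This choice does not involve $E$.

Since $V_\eta + \eta' \subset V_{\eta'}$, any $Q \in D(V_\eta, \eta')$ sends $E(V_{\eta'})$ to $E(V_\eta)$.
By proposition \ref{product}, this action is compatible with multiplication by $R_\rho$ on both sides.
We obtain a morphism of complexes
$$
L(V_{\eta'}, E) \to \Hom_{R_\rho}\left(D(V_\eta, \eta') \otimes_{R_\rho} L_\rho, E(V_\eta)\right), \quad \varphi \mapsto \left(Q \otimes l \mapsto Q\varphi(l)\right).
$$
If we follow it by composition with $u'$, we get the restriction map, which is therefore homotopic to zero.
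\end{proof}

\begin{thm} \label{single}
Let $\rho \leq \eta < 1$ and let $\eta'$ be as in proposition \ref{null}.
For every overconvergent isocrystal $E$ on $X/K$ and every $i$, the following holds.
\begin{enumerate}
\item There is an isomorphism $\mathrm H^i_{\rig}(X, E) \simeq \mathrm H^i(T(V_\eta, E))$, functorial in $E$.
\item The restriction map induces an isomorphism
$$
\mathrm H^i_{\rig}(X, E) \simeq \mathrm{Im}\left(\mathrm H^i_{\dR}(V_{\eta'}, E) \to \mathrm H^i_{\dR}(V_\eta, E)\right).
$$
\end{enumerate}
\end{thm}

\begin{proof}
The sequences \eqref{three} give exact sequences of inverse systems, indexed by $\theta \in [\rho, 1)$,
$$
\mathrm H^i(L(V_\theta, E)) \to \mathrm H^i_{\dR}(V_\theta, E) \to \mathrm H^i(T(V_\theta, E)) \to \mathrm H^{i+1}(L(V_\theta, E)).
$$
The outer systems are essentially zero by proposition \ref{null}.
The middle map therefore induces isomorphisms on $\varprojlim$ and on ${\varprojlim}^1$.
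Its target is a constant system by proposition \ref{constant}.
The first assertion now follows from \eqref{milnor}.

This isomorphism factors through $\mathrm H^i_{\dR}(V_\eta, E)$, so the restriction map is injective.
Let $\omega \in \mathrm H^i_{\dR}(V_{\eta'}, E)$, and let $\omega_0 \in \mathrm H^i_{\rig}(X, E)$ be the class that has the same image in $\mathrm H^i(T(V_{\eta'}, E))$.
Their difference on $V_{\eta'}$ comes from $\mathrm H^i(L(V_{\eta'}, E))$.
It thus vanishes on $V_\eta$, and this proves the second assertion.
\end{proof}

In the example of the origin of the affine line, $T(V_\eta, E)$ is homotopy equivalent to the complex $E(V_\eta) \stackrel x\to E(V_\eta)$, placed in degrees $-1$ and $0$.
We recover the fact that the cohomology of a point is the fiber of $E$.

\begin{thm} \label{artin}
If $X$ is an affine variety of dimension $d$ over $k$ and $E$ is an overconvergent isocrystal on $X/K$, then
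$$
\mathrm H^i_{\rig}(X, E) = 0 \quad \text{for } i > d.
$$
\end{thm}

\begin{proof}
We embed $X$ into some $\mathbb A^n_k$ and lift its equations.
By lemma \ref{descent}, the complex $T(V_\rho, E)$ is homotopy equivalent to a complex placed in degrees $\leq d$.
We conclude with theorem \ref{single}.
\end{proof}

The spectral sequence of an open covering then gives the following bound.

\begin{cor}
If a variety $Y$ of dimension $d$ is the union of $s + 1$ affine open subsets, then $\mathrm H^i_{\rig}(Y, E) = 0$ for $i > d + s$ and every overconvergent isocrystal $E$ on $Y/K$.
\end{cor}

\section{Compact support} \label{support}

Since we have no finiteness, we do not use Poincar\'e duality for $E$.
We only dualize the coherent cohomology of the structural sheaf, for which everything can be written with power series.

For $\eta \leq 1$, we let $F_\eta$ be the space of series
$$
\sum_{\alpha \in \mathbb N^n,\, \beta \in \mathbb N^r} a_{\alpha\beta}\, x^\alpha y^{-\beta-1}
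$$
such that $|a_{\alpha\beta}| \lambda^{|\alpha|} \theta^{-|\beta|} \to 0$ for some $\lambda > 1$ and some $\theta < \eta$ (we write $y^{-\beta-1}$ for $\prod y_i^{-\beta_i - 1}$).
This is an ind-Banach space and an $A[y]$-module, if we discard the terms in which some $y_i$ has a non negative exponent.
We set
$$
N_\eta := \Kos(y - f; F_\eta)[-r].
$$
This complex is placed in degrees $0, \dots, r$, and $N_1$ is the union of the $N_\eta$ for $\eta < 1$.

\begin{lem} \label{koszul}
The complexes $N(f)$ and $N_1$ have the same cohomology.
\end{lem}

\begin{proof}
Let $M$ be an ind-Banach space with an action of $\cV[x]$ by bounded maps, and let $z := y_i^{-1}$.
Up to the identification of $M\langle z \rangle^\dagger$ with $zM\langle z \rangle^\dagger$ in degree $0$, both complexes
$$
M \to M\langle z \rangle^\dagger/(1 - f_iz) \quad \text{and} \quad zM\langle z \rangle^\dagger \xrightarrow{y_i - f_i} zM\langle z \rangle^\dagger
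$$
are quotients, by acyclic subcomplexes, of the complex
$$
M \oplus M\langle z \rangle^\dagger \xrightarrow{(1,\, 1 - f_iz)} M\langle z \rangle^\dagger.
$$
This is functorial in $M$.
We obtain $N(f)$ from $A$ by applying the first construction for all $i$, and $N_1$ by applying the second one.
The constructions attached to different indices commute on the dagger algebras that occur, so we may replace one with the other, one index at a time.
\end{proof}

Until theorem \ref{compact}, we assume that the subset $X$ of $\mathbb A^n_k$ is the zero locus of $m$ functions near each of its points.

\begin{lem} \label{homotopy}
For every $\eta < 1$, there exist $\eta'$ with $\eta \leq \eta' < 1$ and bounded $A$-linear maps $s^j : N^j_\eta \to N^{j-1}_{\eta'}$ for $j > m$, such that $\mathrm d s^j + s^{j+1}\mathrm d$ is the inclusion $N^j_\eta \hookrightarrow N^j_{\eta'}$ for all $j > m$.
\end{lem}

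\begin{proof}
We show by descending induction on $j > m$ that, for every $\eta$, such maps exist in all degrees $\geq j$.
There is nothing to do for $j > r$.
Given $\eta$, we choose $\theta$ with $\eta < \theta < 1$ and apply the induction hypothesis to $\theta$.
The map
$$
u := \mathrm{Id} - s^{j+1}\mathrm d : N^j_\theta \to N^j_1
$$
is bounded and $A$-linear, and it satisfies $\mathrm d u = 0$.

We write $N^j_\theta = \bigoplus_{|I| = j} F_\theta\, e_I$, and we choose $c_\beta \in K^\times$ such that $|c_\beta|/\eta^{|\beta|}$ and its inverse are bounded.
The $u(c_\beta y^{-\beta-1} e_I)$ form a bounded family of cocycles in $N_1^j$.
By proposition \ref{amplitude} and lemma \ref{koszul}, the complex $N_1$ is exact in degree $j$.
By lemma \ref{baire}, our family thus lifts to a bounded family $v_{\beta, I}$ in $N_1^{j-1}$.
We define $s^j$ on $N^j_\eta$ by
$$
s^j\left(\sum a_{\beta, I}\, y^{-\beta-1} e_I\right) := \sum a_{\beta, I}\, c_\beta^{-1} v_{\beta, I} \qquad (a_{\beta, I} \in A).
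$$
The series converges because $a_{\beta, I} c_\beta^{-1}$ tends to zero in a step of $A$.
The map $s^j$ is bounded, it takes values in $N_{\eta'}^{j-1}$ for some $\eta' < 1$, and $\mathrm d s^j = u$ on $N^j_\eta$.
\end{proof}

We now use the open subsets $V_\eta^- := \{x \in \DD : |f_1(x)|, \dots, |f_r(x)| < \eta\}$ of $\tube$.

\begin{prop} \label{coherent}
If $\mathcal F$ is a vector bundle on a neighborhood of $\tube$, then
$$
\mathrm H^q(\tube, \mathrm R\iota^! \mathcal F) = 0 \quad \text{for } q < n - m.
$$
\end{prop}

\begin{proof}
The $V_\eta^-$ form an increasing open covering of $\tube$.
It is therefore enough to show that, with $\eta'$ as in lemma \ref{homotopy}, the map
\begin{equation} \label{trans}
\mathrm H^q(V^-_{\eta'}, \mathrm R\iota^! \mathcal F) \to \mathrm H^q(V^-_\eta, \mathrm R\iota^! \mathcal F)
\end{equation}
is zero for all $q < n - m$.
On an affinoid neighborhood of $V_{\eta'}$, the bundle $\mathcal F$ is a direct summand of a trivial one.
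We may thus assume that $\mathcal F = \cO$.

Fix $\lambda > 1$ and consider the open polydisc $\Delta := \DD^n(\lambda^-) \times \DD^r(\eta^-)$.
The complement of its closed subset $\DD \times \DD^r(\eta^-)$ is covered by the $n$ Stein spaces $\{|x_i| > 1\}$.
Laurent expansions in the \v Cech complex show that the cohomology of $\cO_\Delta$ with support in this closed subset is concentrated in degree $n$.
There, it is the space of series
$$
\sum c_{\alpha\beta}\, x^{-\alpha-1} y^\beta
$$
that converge when all $|x_i| > 1$ and all $|y_i| < \eta$.
The residue pairing identifies this $K[x, y]$-module with the space $F_\eta^*$ of bounded linear forms on $F_\eta$.

The graph of $f$ is a closed subspace of $\Delta$, and its structural sheaf is resolved by $\Kos(y - f; \cO_\Delta)$.
It is isomorphic to an open subset of $\mathbb A^{n, \mathrm{an}}_K$, and it meets $\DD \times \DD^r(\eta^-)$ along $V_\eta^-$.
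We obtain isomorphisms, compatible with restriction,
$$
\mathrm R\Gamma(V^-_\eta, \mathrm R\iota^! \cO) \simeq \Kos(y - f; F^*_\eta)[-n] \simeq N_\eta^*[-n].
$$
A class in the source of \eqref{trans} is thus given by a bounded linear form $\ell$ on $N^j_{\eta'}$ such that $\ell \circ \mathrm d = 0$, where $j = n - q > m$.
By lemma \ref{homotopy}, its restriction to $N^j_\eta$ is $(\ell \circ s^{j+1}) \circ \mathrm d$, which is a coboundary.
\end{proof}

\begin{thm} \label{compact}
Let $X \subset \mathbb A^n_k$ be a closed subvariety which, near each of its points, is set-theoretically defined by $m$ equations.
If $E$ is an overconvergent isocrystal on $X/K$, then
$$
\mathrm H^i_{\rig, \mathrm c}(X, E) = 0 \quad \text{for } i < n - m.
$$
In particular, if $X$ is an affine local complete intersection of pure dimension $d$, then this space is zero for $i < d$.
\end{thm}

\begin{proof}
We apply proposition \ref{coherent} to each term of the complex $E \otimes \Omega^\bullet$, which is placed in non negative degrees.
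For a local complete intersection, we may take $m = n - d$.
\end{proof}

Some hypothesis on the singularities is necessary here: the union of two planes in $\mathbb A^4_k$ that meet at one point has $\mathrm H^1_{\rig, \mathrm c} = K$.

We finally obtain the two forms of the weak Lefschetz theorem.
They apply for instance to any hyperplane section $Z$ of a projective variety $Y$.

\begin{cor}
Let $Y$ be a proper variety, $Z$ a closed subvariety such that $X := Y \setminus Z$ is affine of dimension $d$, and $E$ a convergent isocrystal on $Y/K$.
\begin{enumerate}
\item The map $\mathrm H^i_{Z, \rig}(Y, E) \to \mathrm H^i_{\rig}(Y, E)$ is bijective for $i > d + 1$ and surjective for $i = d + 1$.
\item If $X$ is a local complete intersection of pure dimension $d$, then the map $\mathrm H^i_{\rig}(Y, E) \to \mathrm H^i_{\rig}(Z, E)$ is bijective for $i < d - 1$ and injective for $i = d - 1$.
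\end{enumerate}
\end{cor}

\begin{proof}
On a proper variety, a convergent isocrystal is overconvergent, and its cohomology coincides with its cohomology with compact support.
It only remains to insert theorems \ref{artin} and \ref{compact} into the long exact sequences (see \cite{LS07})
$$
\cdots \to \mathrm H^{i-1}_{\rig}(X, E) \to \mathrm H^i_{Z, \rig}(Y, E) \to \mathrm H^i_{\rig}(Y, E) \to \mathrm H^i_{\rig}(X, E) \to \cdots
$$
and
$$
\cdots \to \mathrm H^i_{\rig, \mathrm c}(X, E) \to \mathrm H^i_{\rig}(Y, E) \to \mathrm H^i_{\rig}(Z, E) \to \mathrm H^{i+1}_{\rig, \mathrm c}(X, E) \to \cdots.
$$
\end{proof}

\end{document}
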